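\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\norm}[1]{\|#1\|_2}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\newcommand{\est}{\widehat\beta}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Fast Rates for Convex Penalties with Arbitrary Designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The lasso and its relatives reach the optimal rate for sparse prediction only under conditions on the design, and no coordinate-separable convex penalty can do without such conditions. In this paper, we show that convexity itself is no obstacle. For every design matrix, we construct a norm on the fitted values such that the penalized least-squares estimator satisfies a sharp oracle inequality with remainder $(2+o(1))\sigma^2s\log(p/s)/n$ as $s/p\to0$. The norm does not depend on the outcome or on the sparsity~$s$. The constant~$2$ is optimal, and it halves the smallest constant that we know of for arbitrary designs, whether the estimator is convex or not. The proof combines a fixed-point argument with convexity and applies to any countable family of subspaces. The result is statistical in nature: it does not give a polynomial-time algorithm.
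\end{abstract}

\section{Introduction}

Least squares with a convex penalty is the most common approach to high-dimensional regression. Its guarantees for prediction come in two forms. \emph{Penalty bounds}, also called slow rate bounds, are valid for every design, but they grow with the size of the coefficients and decay only as $1/\sqrt n$. \emph{Sparsity bounds}, also called fast rate bounds, are of order $s\log(ep/s)/n$ for $s$ non-zero coefficients of any size, but they require restricted eigenvalue or compatibility conditions.

Subset selection satisfies a sparsity bound without any such condition. One would therefore like to know whether the conditions are the price of convexity. The available evidence points in this direction. In particular, Zhang, Wainwright, and Jordan~\cite{ZWJ17} found a design on which every coordinate-separable convex penalty has error of order at least $1/\sqrt n$ for some $2$-sparse vector, even if the penalty is chosen with knowledge of the design and is tuned by an oracle. Their theorem leaves the general case open: \emph{is there, for every design, a convex penalty that attains the fast rate?}

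In this paper, we answer this question affirmatively. For every $X\in\R^{n\times p}$, we construct a norm~$h$ on the column space of~$X$ such that any minimizer $\est$ of $\norm{Y-X\beta}^2+2\sigma h(X\beta)$ satisfies
\begin{equation}\label{eq:intro}
\frac1n\,\E\norm{X(\est-\beta^*)}^2\le\frac{\sigma^2s}{n}\Big(2+\sqrt{2\log(2ep/s)}\Big)^2
\end{equation}
for all $s\in\{1,\dots,p\}$ and all $s$-sparse regression vectors~$\beta^*$. As $s/p\to0$, the right-hand side is equivalent to the minimax risk for orthogonal designs, including the constant. Hence, \eqref{eq:intro} also shows that orthogonal designs are asymptotically the hardest ones for sparse prediction.

Our starting point is the approach of Lederer, Yu, and Gaynanova~\cite{LYG19} to penalty bounds. They first use a fixed-point theorem to calibrate all terms of a composite penalty against the noise at once. Convexity then yields a prediction bound in which no condition on the design is needed. We follow the same two steps. However, our fixed point calibrates the entire dual ball of the penalty rather than a vector of tuning parameters, and this turns the penalty bound into a sparsity bound.

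The remainder of this section fixes the setting and reviews earlier work. Section~\ref{sec:general} contains the existence lemma and the oracle inequality. Section~\ref{sec:examples} treats sparse regression, unknown noise levels, aggregation, groups, change points, and compressed sensing. Section~\ref{sec:discussion} discusses the limitations. The Appendix contains the proofs. Readers who are mainly interested in sparse regression can go from Display~\eqref{eq:estimator} straight to Corollary~\ref{cor:sparse}.

\subsection*{Setting and Notation}

\paragraph{Model} We observe
\begin{equation}\label{eq:model}
Y=f+\varepsilon
\end{equation}
with an unknown mean $f\in\R^n$ and noise $\varepsilon\in\R^n$, and we are given a fixed design matrix $X\in\R^{n\times p}$ with column space~$W$. We want to estimate~$f$. The linear model corresponds to $f=X\beta^*$, but we do not require $f\in W$. The columns $X_1,\dots,X_p$ can have any lengths and any correlations. Throughout, $Z$ is a standard normal vector in~$\R^n$, $\chi^2_\nu$ is a chi-squared variable with $\nu$ degrees of freedom, $\dist$ is the Euclidean distance, and $\|\beta\|_0$ is the number of non-zero entries of~$\beta$.

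\paragraph{Estimators} For a norm $h$ on~$W$ and a tuning parameter $\lambda>0$, we consider
\begin{equation}\label{eq:estimator}
\est^\lambda\in\argmin_{\beta\in\R^p}\big\{\norm{Y-X\beta}^2+2\lambda\,h(X\beta)\big\}\,.
\end{equation}
The penalty $\beta\mapsto h(X\beta)$ is a seminorm that does not depend on~$Y$. The fit $X\est^\lambda$ exists and is unique.

\paragraph{Form of the Penalties} We describe the norms by their dual balls. For a closed, convex, and symmetric set $K\subset\R^n$ and for $\mu\in W$, we write
\begin{equation}\label{eq:support}
h(\mu):=\sup_{z\in K}\ip z\mu\qquad\text{and}\qquad F(\mu):=\{z\in K:\ip z\mu=h(\mu)\}\,.
\end{equation}
The set $F(\mu)$ is the face of $K$ in direction~$\mu$, or equivalently, the subdifferential of $h$ at~$\mu$.

\paragraph{Candidate Subspaces} The structure that we want to exploit is given by a finite or countable family $(V_m)_{m\in\M}$ of linear subspaces that together span~$W$. In sparse regression, these are the spans of subsets of the columns. The subspaces can overlap or be nearly parallel. We denote the dimension of $V_m$ by~$d_m$ and the orthogonal projections onto $V_m$ and $V_m^\perp$ by $P_m$ and~$Q_m$. We fix thresholds $t_m>0$ such that
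\begin{equation}\label{eq:kraft}
\sum_{m\in\M}\Prob\big(\chi^2_{d_m+2}>t_m\big)<1\,,
\end{equation}
and we set $r_m:=\sqrt{d_m+t_m}$. A convenient choice is
\begin{equation}\label{eq:weights}
t_m=\big(\sqrt{d_m+2}+\sqrt{2x_m}\,\big)^2\qquad\text{for weights $x_m\ge0$ with}\quad\sum_{m\in\M}e^{-x_m}\le1\,.
\end{equation}
Indeed, the mean of $(\chi^2_\nu)^{1/2}$ is strictly smaller than $\sqrt\nu$, so that Gaussian concentration makes the $m$th term in~\eqref{eq:kraft} strictly smaller than $e^{-x_m}$.

\paragraph{Assumption on the Noise Distributions} We assume that for some $\sigma>0$,
\begin{equation}\label{eq:noise}
\E\psi(\varepsilon)\le\E\psi(\sigma Z)\qquad\text{for all convex functions }\psi:\R^n\to[0,\infty)\,.
\end{equation}
The main case is $\varepsilon\sim\mathcal N(0,\sigma^2\mathrm I)$. By Jensen's inequality, the assumption also covers centered Gaussian noise whose covariance matrix has eigenvalues at most~$\sigma^2$, as well as independent centered entries that are bounded by $\sigma\sqrt{2/\pi}$ in absolute value.

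\subsection*{Relations to Existing Literature}

Sparsity bounds for the lasso and the slope estimator are known under restricted eigenvalue conditions~\cite{BRT09,BLT18}. The slope estimator attains the exact constant~$2$ for orthogonal and for independent Gaussian designs~\cite{SC16}. Without conditions on the design, the lasso can be confined to the slow rate~\cite{FS11,DHL17}, and a compatibility condition is necessary for it to reach the fast rate~\cite{Bellec18}. The lower bound of~\cite{ZWJ17} extends the slow rate to separable penalties. For random designs, \cite{KKMR21} shows that linear preconditioning does not rescue the lasso either. Positive results for ill-conditioned designs assume few outlying eigenvalues~\cite{KKMR23}, latent structure~\cite{KKMR24}, partial randomness of the design~\cite{Buhai25}, or a random support~\cite{CMS25}. These methods run in polynomial time, while ours is not known to. On the other hand, our bound holds for all designs and all supports.

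Outside the class~\eqref{eq:estimator}, the fast rate is available for all designs through model selection~\cite{BM01}, exponential weights~\cite{LB06,RT11}, and $Q$-aggregation~\cite{DRZ12,Bellec18b}. The best constants that we know of are those of~\cite{LB06}, whose remainder is $\sigma^2(d_m+4x_m)$ in the notation of~\eqref{eq:weights}. In sparse regression, this amounts to $(4+o(1))\sigma^2s\log(p/s)$, twice the minimax risk for orthogonal designs~\cite{DJ94,SC16}. The same factor separates the general from the orthogonal case in the work of Foster and George on risk inflation~\cite{FG94}. Our remainder is $(2+o(1))\sigma^2x_m$ whenever $x_m/(d_m+1)\to\infty$, which closes this gap. When $d_m$ is much larger than~$x_m$, the remainder of~\cite{LB06} is the smaller one.

The convexity step of our proof is the subdifferential argument in~\cite{KLT11,LYG19}, except that we keep the subgradient at the comparison point instead of applying H\"older's inequality. The resulting quantity, the distance of the noise from a scaled subdifferential, is known to govern proximal denoising~\cite{OH16} and convex recovery~\cite{CRPW12}. Those papers evaluate it for given norms. Our contribution is a norm that makes it small on all candidate subspaces simultaneously.

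The use of a fixed point to calibrate the penalty comes from~\cite{LYG19}. Brouwer's theorem is applied there; our map acts on convex sets and is monotone, so that iteration suffices. The iteration resembles the deletion argument that finds a subgraph of large minimum degree in a dense graph, and also the construction of convex floating bodies~\cite{SW90}. For one-dimensional subspaces, the resulting condition is related to the Gaussian Minkowski problem~\cite{HXZ21}. The outside results that we need are classical and are stated in the Appendix.

\section{General Result}\label{sec:general}

We first have to find a suitable dual ball. For a penalty bound, it is enough that $\lambda K$ contains the noise. For a sparsity bound, the noise must be close to the face $\lambda F(\theta)$ for each $\theta\in V_m$.

The obvious candidate $\{z:\norm{P_mz}^2\le t_m\text{ for all }m\}$, which is dual to an atomic norm in the sense of~\cite{CRPW12}, does not have this property. For example, take the lines spanned by $e_1$ and by $\cos(\alpha)e_1\pm\sin(\alpha)e_j$, $j\in\{2,\dots,n\}$, where $e_1,\dots,e_n$ is the standard basis, and take a common threshold~$t$. The face in direction~$e_1$ is
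\[
\big\{z:z_1=\sqrt t,\ |z_j|\le\sqrt t\,\tan(\alpha/2)\text{ for }j\ge2\big\}\,.
\]
It shrinks to a point as $\alpha\to0$, and its mean squared distance from $Z$ tends to $n+t$. The face can be enlarged by tightening the constraint that belongs to~$e_1$. In general, however, this shrinks other faces, so that all constraints have to be balanced against each other. The following lemma shows that this is always possible.

\begin{lemma}[Existence]\label{lem:existence}
Under Condition~\eqref{eq:kraft}, there are closed, convex, and symmetric sets $B_m\subset V_m$ such that
\[
K:=\{z\in\R^n:P_mz\in B_m\text{ for all }m\in\M\}
\]
satisfies $\Prob(Z\in K)>0$ and
\begin{equation}\label{eq:fixedpoint}
\norm{P_mz}^2+2\log\frac1{\Prob(P_mz+Q_mZ\in K)}\le t_m\qquad\text{for all }z\in K,\ m\in\M\,.
\end{equation}
The function $h$ in~\eqref{eq:support} is a norm on~$W$, and $F(\mu)$ is non-empty for all $\mu\in W$.
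\end{lemma}

\noindent Inequality~\eqref{eq:fixedpoint} is implicit in~$K$. It says that every slice of $K$ orthogonal to a candidate subspace is either empty or of large Gaussian measure. This includes the slices at the boundary of~$K$, which lie in the faces that we care about. We obtain $K$ by starting from $\R^n$ and repeatedly deleting the slices that violate the inequality. The deletions preserve convexity. Moreover, each slice is deleted at most once, so that the total loss of Gaussian measure is at most the sum in~\eqref{eq:kraft}, however many rounds are needed.

From now on, $K$, $h$, and $F$ are those of Lemma~\ref{lem:existence}. They depend only on the subspaces and the thresholds. Our main result is the following.

\begin{theorem}[Sparsity bound]\label{thm:main}
Assume~\eqref{eq:kraft} and~\eqref{eq:noise}, and let $\lambda\ge\sigma$. For every $f\in\R^n$, the estimator~\eqref{eq:estimator} satisfies
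\[
\E\norm{X\est^\lambda-f}^2\le\inf_{m\in\M}\Big\{\norm{f-P_mf}^2+\lambda^2(d_m+t_m)\Big\}\,.
\]
Moreover, for every $m\in\M$ and $x>0$, it holds with probability at least $1-e^{-x}$ that
\[
\norm{X\est^\lambda-f}^2\le\norm{f-P_mf}^2+\lambda^2\big(r_m+\sqrt{2x}\,\big)^2\,.
\]
\end{theorem}

\noindent To interpret the result, take $\lambda=\sigma$ and the thresholds~\eqref{eq:weights}. Then, for every $\delta>0$,
\[
\E\norm{X\est^\sigma-f}^2\le\inf_{m\in\M}\Big\{\norm{f-P_mf}^2+2(1+\delta)\sigma^2x_m+(2+1/\delta)\sigma^2(d_m+2)\Big\}\,.
\]
This is the form of the oracle inequalities in Gaussian model selection~\cite{BM01}. Thus, a single norm can take the place of model selection over any countable family of subspaces.

We highlight four further properties. First, the angles between the subspaces enter the norm but not the bound. Second, the remainder does not depend on the size of~$f$. Third, the approximation error has leading constant one, both in expectation and in deviation. Fourth, the fit is a proximal map of~$Y$ and hence $1$-Lipschitz, while the fit of subset selection is discontinuous.

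\section{Examples}\label{sec:examples}

We now specialize Theorem~\ref{thm:main}. We always use the thresholds~\eqref{eq:weights} and write $\est:=\est^\sigma$.

\paragraph{Sparse regression} For each non-empty $S\subset\{1,\dots,p\}$ of size~$s$, let $V_S$ be the span of the columns in~$S$, and let $x_S:=s\log(2ep/s)$. Since $\binom ps\le(ep/s)^s$, we have $\sum_Se^{-x_S}\le\sum_{s\ge1}2^{-s}=1$. Using $d_S\le s$, $d_S+2\le3s$, and $1+(\sqrt3+a)^2\le(2+a)^2$ for $a\ge0$, we find
\[
r_S^2\le\rho(s):=s\Big(2+\sqrt{2\log(2ep/s)}\Big)^2\,.
\]
If $\|\beta\|_0\le s$, then $X\beta\in V_S$ for some $S$ of size~$s$. The theorem therefore gives the following result, which contains~\eqref{eq:intro}.

\begin{corollary}[Fast rate for every design]\label{cor:sparse}
For every $X\in\R^{n\times p}$, there is a norm~$h$ on~$W$, depending only on~$X$, such that for all $f\in\R^n$ and all noise distributions that satisfy~\eqref{eq:noise},
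\[
\frac1n\,\E\norm{X\est-f}^2\le\min_{1\le s\le p}\ \min_{\|\beta\|_0\le s}\Big\{\frac1n\norm{X\beta-f}^2+\frac{\sigma^2\rho(s)}n\Big\}\,.
\]
\end{corollary}

We compare this with three known results. First, for $p\ge n\ge4$ and $R\ge8\sigma/\sqrt n$, the design of~\cite[Theorem~1]{ZWJ17} forces an error of order at least $\min\{\sigma^2,\sigma R/\sqrt n\}$ on separable convex penalties, for some $2$-sparse $\beta^*$ with $\|\beta^*\|_1\le R$. On the same design, our estimator has error of order at most $\sigma^2\log(p)/n$ for all $2$-sparse vectors.

Second, $\rho(s)=(2+o(1))s\log(p/s)$ as $s/p\to0$. For $X=\mathrm I_{p\times p}$ and $\varepsilon\sim\mathcal N(0,\sigma^2\mathrm I)$, the minimax risk over $s$-sparse vectors is $(2+o(1))\sigma^2s\log(p/s)$ in the same limit~\cite{DJ94,SC16}. For this noise, we conclude that
\[
\sup_{n,\ X\in\R^{n\times p}}\ \inf_{\widehat f}\ \sup_{\|\beta^*\|_0\le s}\E\norm{\widehat f-X\beta^*}^2=(2+o(1))\,\sigma^2s\log(p/s)\,,
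\]
where the infimum is over all estimators. The upper bound is attained without knowledge of~$s$. Similarly, $\rho(s)\le s\rho(1)$ shows that the risk of $\est$ exceeds $\sigma^2\max\{\|\beta^*\|_0,1\}$ by at most the factor $\rho(1)=(2+o(1))\log p$. The risk inflation that is optimal for orthogonal designs~\cite{FG94} can thus be achieved for every design, although by shrinkage rather than by selection.

Third, the same estimator satisfies a penalty bound. We use Maurey's sampling argument as in~\cite{RT11}. Suppose that $\norm{X_j}^2\le n$ for all~$j$, that $f=X\beta^*$, and that $R:=\|\beta^*\|_1>0$. Draw $s$ independent vectors, each equal to $R\operatorname{sign}(\beta_j^*)X_j$ with probability $|\beta^*_j|/R$. Their average uses at most $s$ columns and has mean squared distance at most $nR^2/s$ from~$f$. With $a:=\sqrt{\rho(1)}$ and $s:=\lceil R\sqrt n/(\sigma a)\rceil$, the corollary gives
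\[
\frac1n\,\E\norm{X(\est-\beta^*)}^2\le\frac{R^2}{s}+\frac{\sigma^2a^2s}{n}\le\frac{2a\sigma\|\beta^*\|_1}{\sqrt n}+\frac{a^2\sigma^2}n\,.
\]
Since $a\sim\sqrt{2\log p}$, the first term agrees with the lasso bound $2\|X^\top\varepsilon\|_\infty\|\beta^*\|_1/n$ of~\cite{LYG19} in the worst case over designs.

\paragraph{Square-root version} The choice $\lambda=\sigma$ requires the noise level. As for the lasso~\cite{BCW11,SZ12}, this can be avoided by taking the square root of the loss. For $\eta\in(0,1/3)$, let
\[
\widetilde\beta\in\argmin_{\beta\in\R^p}\Big\{\norm{Y-X\beta}+\frac{h(X\beta)}{(1-2\eta)\sqrt n}\Big\}\,.
\]
As emphasized in~\cite{LYG19}, such a change of the link function only moves the estimator along the tuning parameter path. Locating it on this path gives the following bound for a general family of subspaces.

\begin{proposition}[Unknown noise level]\label{prop:sqrt}
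Let $\varepsilon\sim\mathcal N(0,\sigma^2\mathrm I)$, $f\in V_m$, and $x>0$. If $r_m+\sqrt{2x}+1\le\eta\sqrt n$, then with probability at least $1-4e^{-x}$,
\[
\norm{X\widetilde\beta-f}\le\frac{1+\eta}{1-3\eta}\,\sigma\big(r_m+\sqrt{2x}\,\big)\,.
\]
\end{proposition}

\noindent In sparse regression with $s/p\to0$ and $s\log(p/s)/n\to0$, one can thus come arbitrarily close to the constant~$2$ without knowing $s$ or~$\sigma$.

\paragraph{Weighted lasso and aggregation} Suppose that the columns are non-zero, and take only the $p$ lines that they span, with weights $x_j=\log p$. Each $B_j$ is then an interval, so that $K=\{z:|\ip z{X_j}|\le w_j\text{ for all }j\}$ for some $w_1,\dots,w_p\in(0,\infty)$. Linear programming duality gives $h(\mu)=\min\{\sum_jw_j|\beta_j|:X\beta=\mu\}$. Hence, $\est$ has the same fit as the weighted lasso
\[
\argmin_{\beta\in\R^p}\Big\{\norm{Y-X\beta}^2+2\sigma\sum_{j=1}^pw_j|\beta_j|\Big\}\,.
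\]
In this case, Lemma~\ref{lem:existence} simply provides a vector of tuning parameters, and the theorem yields
\[
\E\norm{X\est-f}^2\le\min_{1\le j\le p}\ \min_{b\in\R}\norm{bX_j-f}^2+\sigma^2\big(2+\sqrt{2\log p}\,\big)^2\,.
\]
A weighted lasso therefore solves model selection aggregation for any $p$ fixed candidates with remainder $(2+o(1))\sigma^2\log p$, compared to $4\sigma^2\log p$ in~\cite{LB06,DRZ12}. This also shows that the lower bound of~\cite{ZWJ17} cannot be extended from $2$-sparse to $1$-sparse vectors.

\paragraph{Group structures} Consider $k$ possibly overlapping groups of size at most~$g$ that cover $\{1,\dots,p\}$. To each choice of $s\ge1$ groups, we assign the span of their columns and the weight $s\log(2ek/s)$. If $f=X\beta^*$ and the support of $\beta^*$ is covered by $s$ groups, we obtain
\[
\frac1n\,\E\norm{X(\est-\beta^*)}^2\le\frac{\sigma^2}n\big(3sg+4+4s\log(2ek/s)\big)\,.
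\]
The overlaps and the correlations within and between the groups play no role.

\paragraph{Piecewise polynomial signals} Let $X=\mathrm I_{n\times n}$ and $l\ge1$. To each partition of $\{1,\dots,n\}$ into $s$ intervals, we assign the space of piecewise polynomials of degree less than~$l$ and the weight $s\log(2en/s)$. There are at most $\binom ns$ such partitions, and each space has dimension at most~$ls$. For every such signal $f$ with $s$ pieces, we find
\[
\frac1n\,\E\norm{\est-f}^2\le\frac{\sigma^2s}n\Big(\sqrt{2l+2}+\sqrt{2\log(2en/s)}\Big)^2\,.
\]
The fast rates for total variation denoising and trend filtering involve conditions on the lengths of the pieces~\cite{GLCS20}. Our bound does not.

\paragraph{Compressed sensing with coherent dictionaries} Finally, view $X$ as a dictionary, and suppose that a signal $\theta\in W$ is observed only through $A\theta$, where $A\in\R^{N\times n}$ has independent standard normal entries. The norm~$h$ does not depend on~$A$.

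\begin{proposition}[Exact recovery]\label{prop:cs}
Fix $\theta\in V_m$ and $x>0$. If $N>1+(r_m+\sqrt{2x})^2$, then with probability at least $1-e^{-x}$, the vector $\theta$ is the unique minimizer of $h(\mu)$ over all $\mu\in W$ with $A\mu=A\theta$.
\end{proposition}

\noindent Hence, for every dictionary, however coherent, norm minimization recovers a given $s$-sparse combination of atoms from $(2+o(1))s\log(p/s)$ measurements. Taking $X=\Sigma^{1/2}$ gives the same sample size for noiseless regression with $\mathcal N(0,\Sigma)$ covariates and any known invertible~$\Sigma$. The lower bounds for preconditioned $\ell_1$-norms in~\cite{KKMR21} therefore do not extend to general norms.

\section{Discussion}\label{sec:discussion}

The conditions on the design in known sparsity bounds reflect the choice of the penalty, and they are not required by convexity. If the penalty is adapted to the design, one estimator satisfies both a sparsity bound with the optimal constant and a penalty bound, for all designs.

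Our result has an important limitation. The construction visits every candidate subspace, of which there are exponentially many in sparse regression, and it defines the dual ball as a limit. We do not claim that the norm can be computed efficiently, and we do not settle whether a polynomial-time estimator can attain the fast rate for all designs. There is evidence against this~\cite{ZWJ14,BDT24,KKMR24}. Our theorem does restrict how such a claim could be proved: a lower bound for convex relaxations has to use their size or their structure, because the class of all norm penalties contains an optimal estimator.

\appendix
\section{Proofs}

We first establish three auxiliary lemmas. Lemma~\ref{lem:slices} is used for the existence result, Lemma~\ref{lem:existence}. Lemmas~\ref{lem:convexity} and~\ref{lem:faces} hold for any set $K$ with the properties listed in Lemma~\ref{lem:existence} and are not used in its proof. Together, these results give Theorem~\ref{thm:main} and the two propositions.

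Besides standard convex analysis, we use the following four facts. Here, $G$ is a standard normal vector in a Euclidean space.

\begin{itemize}
\item[(F1)] \emph{Pr\'ekopa's theorem}~\cite{Prekopa73}. If $\varphi(u,w)$ is log-concave in $(u,w)$, then $u\mapsto\int\varphi(u,w)\,dw$ is log-concave.

\item[(F2)] \emph{Talagrand's transportation inequality}~\cite{Talagrand96}. The squared $2$-Wasserstein distance between a distribution~$\nu$ and the law of~$G$ is at most twice the Kullback--Leibler divergence of $\nu$ from that law. If $\nu$ is the law of $G$ conditioned on a closed set~$C$ of positive probability, this yields
\[
\E\dist^2(G,C)\le2\log\frac1{\Prob(G\in C)}\,.
\]

\item[(F3)] \emph{Gaussian concentration}~\cite[Theorem~5.5]{BLM13}. If $\phi$ is $1$-Lipschitz, then $\E e^{a(\phi(G)-\E\phi(G))}\le e^{a^2/2}$ for all $a\in\R$. In particular, $\phi(G)$ has variance at most one, and each one-sided deviation from the mean by $\sqrt{2x}$ has probability at most~$e^{-x}$.

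\item[(F4)] \emph{Gordon's theorem}~\cite{Gordon88}, see also~\cite{CRPW12}. If $T$ is a non-empty subset of the unit sphere of~$\R^n$ and $A\in\R^{N\times n}$ has independent standard normal entries, then with probability at least $1-e^{-x}$,
\[
\inf_{v\in T}\norm{Av}\ge\sqrt{N-1}-\E\sup_{v\in T}\ip Zv-\sqrt{2x}\,.
\]
\end{itemize}

\subsection{Auxiliary Lemmas}

\begin{lemma}\label{lem:slices}
Let $C\subset\R^n$ be closed, convex, and symmetric, and let $m\in\M$. Then, the set
\[
B_m(C):=\Big\{u\in V_m:\ e^{-\norm u^2/2}\,\Prob(u+Q_mZ\in C)\ge e^{-t_m/2}\Big\}
\]
is closed, convex, and symmetric.
\end{lemma}

\begin{lemma}\label{lem:convexity}
For all $\mu,\mu'\in W$, $z\in F(\mu)$, and $z'\in F(\mu')$, it holds that
\begin{equation}\label{eq:monotone}
\ip{z-z'}{\mu-\mu'}\ge0\,.
\end{equation}
For $\lambda>0$, a vector $\mu\in W$ equals $X\est^\lambda$ if and only if $Y-\mu\in\lambda F(\mu)$. Moreover, for every $\theta\in W$ and every realization of the noise,
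\begin{equation}\label{eq:pathwise}
\norm{X\est^\lambda-f}^2\le\norm{\theta-f}^2+\dist^2\big(\varepsilon,\lambda F(\theta)\big)\,.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:faces}
Let $m\in\M$ and $\theta\in V_m$. Then, $\E\dist^2(Z,F(\theta))\le r_m^2$. If~\eqref{eq:noise} holds and $\lambda\ge\sigma$, then also
\[
\E\dist^2\big(\varepsilon,\lambda F(\theta)\big)\le\lambda^2r_m^2
\]
and, for all $x>0$,
\[
\Prob\Big(\dist\big(\varepsilon,\lambda F(\theta)\big)>\lambda\big(r_m+\sqrt{2x}\,\big)\Big)\le e^{-x}\,.
\]
\end{lemma}

\subsection{Proofs of the Auxiliary Lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:slices}]
Write $q(u):=\Prob(u+Q_mZ\in C)$ for $u\in V_m$. Since $C$ is convex, the function $(u,w)\mapsto\mathbf 1_C(u+w)\,e^{-\norm w^2/2}$ is log-concave on $V_m\times V_m^\perp$. Hence, $q$ is log-concave by~(F1). (If $V_m^\perp=\{0\}$, then $q=\mathbf 1_C$, and this is immediate.)

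Since $C$ is closed, $u_i\to u$ implies $\limsup_i\mathbf 1_C(u_i+w)\le\mathbf 1_C(u+w)$ for every~$w$. The reverse Fatou lemma then gives $\limsup_iq(u_i)\le q(u)$, so that $q$ is upper semicontinuous. Finally, $q$ is even because $C$ and the law of~$Z$ are symmetric.

Multiplication by $e^{-\norm u^2/2}$ preserves these three properties, and $B_m(C)$ is a superlevel set of the product.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:convexity}]
By the definitions in~\eqref{eq:support},
\[
\ip{z-z'}{\mu-\mu'}=\big(h(\mu)-\ip{z'}\mu\big)+\big(h(\mu')-\ip z{\mu'}\big)\ge0\,,
\]
which is~\eqref{eq:monotone}.

Next, extend $h$ to~$\R^n$ by the formula in~\eqref{eq:support}. Since $V_m\subset W$ for all~$m$, we have $K+W^\perp=K$, so that $h=\infty$ outside~$W$. Thus, $X\est^\lambda$ is the unique minimizer of $\norm{Y-\mu}^2+2\lambda h(\mu)$ over $\mu\in\R^n$. The subdifferential of the support function $h$ at~$\mu$ is $F(\mu)$~\cite[Corollary~23.5.3]{Rockafellar70}. The optimality condition therefore reads $Y-\mu\in\lambda F(\mu)$.

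Now let $\mu:=X\est^\lambda$ and $z\in F(\theta)$. Inequality~\eqref{eq:monotone} gives $\ip{Y-\mu-\lambda z}{\mu-\theta}\ge0$. Inserting $Y=f+\varepsilon$, we find
\[
2\ip{\mu-f}{\mu-\theta}\le2\ip{\varepsilon-\lambda z}{\mu-\theta}\le\norm{\varepsilon-\lambda z}^2+\norm{\mu-\theta}^2\,.
\]
The left-hand side equals $\norm{\mu-f}^2+\norm{\mu-\theta}^2-\norm{\theta-f}^2$. Canceling $\norm{\mu-\theta}^2$ and minimizing over $z\in F(\theta)$ yields~\eqref{eq:pathwise}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:faces}]
Pick any $z\in F(\theta)$, and set
\[
u:=P_mz\qquad\text{and}\qquad C:=\{w\in V_m^\perp:u+w\in K\}\,.
\]
Since $\theta\in V_m$, every $w\in C$ satisfies $\ip{u+w}\theta=\ip z\theta=h(\theta)$. Hence, the entire slice $u+C$ lies in $F(\theta)$, and
\[
\dist^2(Z,F(\theta))\le\norm{P_mZ-u}^2+\dist^2(Q_mZ,C)\,.
\]
We take expectations, apply~(F2) in the space $V_m^\perp$, and then use~\eqref{eq:fixedpoint}. This gives
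\[
\E\dist^2(Z,F(\theta))\le d_m+\norm u^2+2\log\frac1{\Prob(u+Q_mZ\in K)}\le d_m+t_m=r_m^2\,.
\]

For $\lambda\ge\sigma$, the vector $\lambda Z$ has the law of $\sigma Z$ plus an independent centered Gaussian vector. Assumption~\eqref{eq:noise} and Jensen's inequality thus give $\E\psi(\varepsilon)\le\E\psi(\lambda Z)$ for all convex $\psi\ge0$. The function $\Delta:=\dist(\cdot,\lambda F(\theta))$ is non-negative and convex, because $F(\theta)$ is convex. Moreover, $\Delta(\lambda Z)=\lambda\dist(Z,F(\theta))$. The choice $\psi=\Delta^2$ proves the second claim.

For $a>0$, the choice $\psi=e^{a\Delta/\lambda}$ and~(F3) give
\[
\E e^{a\Delta(\varepsilon)/\lambda}\le\E e^{a\dist(Z,F(\theta))}\le e^{ar_m+a^2/2}\,.
\]
Markov's inequality with $a=\sqrt{2x}$ proves the third claim.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:existence}}

\begin{proof}
We proceed in four steps. We construct~$K$, bound the Gaussian measure that is lost in the construction, verify Inequality~\eqref{eq:fixedpoint}, and show that $h$ is a norm.

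\medskip\noindent\emph{Step 1: Construction.} Let $m_1,m_2,\dots$ be a sequence in which every element of~$\M$ appears infinitely often. Define $K_0:=\R^n$ and
\[
K_i:=\big\{z\in K_{i-1}:P_{m_i}z\in B_{m_i}(K_{i-1})\big\}\qquad\text{for }i\ge1\,.
\]
By Lemma~\ref{lem:slices} and induction, these sets are closed, convex, and symmetric. So are the sets
\[
B_m:=\bigcap_{i:\,m_i=m}B_m(K_{i-1})\qquad\text{and}\qquad K:=\bigcap_{i\ge0}K_i=\{z:P_mz\in B_m\text{ for all }m\in\M\}\,.
\]

\medskip\noindent\emph{Step 2: Gaussian measure.} Fix $m\in\M$, and let
\[
R_m:=\bigcup_{i:\,m_i=m}(K_{i-1}\setminus K_i)
\]
be the Borel set of all points that are deleted in the rounds that belong to~$m$. Fix also $u\in V_m$, and write $L:=u+V_m^\perp$. All points of $L$ have the same projection $u$ onto~$V_m$. Therefore, a round $i$ with $m_i=m$ deletes nothing from~$L$ if $u\in B_m(K_{i-1})$, and it deletes all of $K_{i-1}\cap L$ otherwise.

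If the second case never occurs, then $R_m\cap L$ is empty. If it occurs for the first time in round~$i$, then nothing of~$L$ is left for later rounds, so that $R_m\cap L=K_{i-1}\cap L$. Since $u\notin B_m(K_{i-1})$, we then have
\[
\Prob(u+Q_mZ\in R_m)=\Prob(u+Q_mZ\in K_{i-1})<e^{(\norm u^2-t_m)/2}\,.
\]
In both cases,
\[
\Prob(u+Q_mZ\in R_m)\le\min\big\{1,e^{(\norm u^2-t_m)/2}\big\}=\Prob\big(\chi_2^2>t_m-\norm u^2\big)\,.
\]
The vectors $P_mZ$ and $Q_mZ$ are independent, and $\norm{P_mZ}^2$ is chi-squared with $d_m$ degrees of freedom. Integrating over $u=P_mZ$ thus yields
\[
\Prob(Z\in R_m)\le\Prob\big(\chi^2_{d_m+2}>t_m\big)\,.
\]
The complement of $K$ is the union of the sets~$R_m$. Condition~\eqref{eq:kraft} therefore gives $\Prob(Z\in K)>0$.

\medskip\noindent\emph{Step 3: Fixed-point property.} Let $z\in K$, $m\in\M$, and $u:=P_mz$. For each of the infinitely many $i$ with $m_i=m$, we have $z\in K_i$, and hence
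\[
e^{-\norm u^2/2}\,\Prob(u+Q_mZ\in K_{i-1})\ge e^{-t_m/2}\,.
\]
The sets $K_{i-1}$ decrease to~$K$, so that the probabilities converge to $\Prob(u+Q_mZ\in K)$. Passing to the limit and taking logarithms gives~\eqref{eq:fixedpoint}.

\medskip\noindent\emph{Step 4: The norm.} A convex set of positive measure has an interior point. By symmetry and convexity, $K$ then contains a ball around the origin. Thus, $h(\mu)>0$ for $\mu\ne0$.

Next, choose finitely many of the subspaces that span~$W$. The maximum of $\norm{P_mz}$ over these subspaces is a norm on~$W$, and it is bounded on~$K$, since~\eqref{eq:fixedpoint} implies $\norm{P_mz}^2\le t_m$. Hence, $K\cap W$ is compact. Because $K=(K\cap W)+W^\perp$, the supremum in~\eqref{eq:support} is finite and attained for every $\mu\in W$. Finally, $h$ is subadditive and absolutely homogeneous as the support function of a symmetric set.
\end{proof}

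\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Fix $m\in\M$, and set $\theta:=P_mf$, which is a deterministic element of~$V_m$. By~\eqref{eq:pathwise},
\[
\norm{X\est^\lambda-f}^2\le\norm{f-P_mf}^2+\dist^2\big(\varepsilon,\lambda F(\theta)\big)\,.
\]
By Lemma~\ref{lem:faces}, the last term has expectation at most $\lambda^2(d_m+t_m)$. Taking the infimum over~$m$ gives the first claim. By the same lemma, the last term is at most $\lambda^2(r_m+\sqrt{2x})^2$ with probability at least $1-e^{-x}$. This gives the second claim.
\end{proof}

\subsection{Proofs for the Examples}

\begin{proof}[Proof of Proposition~\ref{prop:sqrt}]
We set
\[
r:=r_m+\sqrt{2x}\,,\qquad c:=(1-2\eta)\sqrt n\,,\qquad\lambda_-:=\sigma\,,\qquad\lambda_+:=\frac{1+\eta}{1-3\eta}\,\sigma\,.
\]
We show that $X\widetilde\beta=X\est^\lambda$ for some $\lambda\in(\lambda_-,\lambda_+)$ and then bound the error on this interval.

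By~(F3), it holds that $\sqrt n-1\le\E\norm Z\le\sqrt n$. Moreover, $1+\sqrt{2x}\le\eta\sqrt n$ by assumption. Lemma~\ref{lem:faces} and~(F3) therefore show that with probability at least $1-4e^{-x}$,
\begin{equation}\label{eq:event}
\big|\norm\varepsilon-\sigma\sqrt n\big|\le\eta\sigma\sqrt n\qquad\text{and}\qquad\dist\big(\varepsilon,\lambda F(f)\big)\le\lambda r\quad\text{for }\lambda\in\{\lambda_-,\lambda_+\}\,.
\end{equation}
We work on this event.

Define $z_\lambda:=(Y-X\est^\lambda)/\lambda$, which lies in $F(X\est^\lambda)$ by Lemma~\ref{lem:convexity}. For $\lambda\in\{\lambda_-,\lambda_+\}$, Inequality~\eqref{eq:pathwise} with $\theta=f$ gives $\norm{z_\lambda-\varepsilon/\lambda}\le r<\eta\sqrt n$. Together with~\eqref{eq:event}, this implies
\begin{equation}\label{eq:bracket}
\norm{z_{\lambda_+}}<c<\norm{z_{\lambda_-}}\,.
\end{equation}

The fit $\widetilde\mu:=X\widetilde\beta$ minimizes $c\norm{Y-\mu}+h(\mu)$. Let $\widetilde\lambda:=\norm{Y-\widetilde\mu}/c\ge0$. By the optimality conditions, there is a $\widetilde z\in F(\widetilde\mu)$ such that $Y-\widetilde\mu=\widetilde\lambda\widetilde z$ and $\norm{\widetilde z}\le c$, with $\norm{\widetilde z}=c$ if $\widetilde\lambda>0$. For every $\lambda>0$, Inequality~\eqref{eq:monotone} gives $\ip{\widetilde z-z_\lambda}{\lambda z_\lambda-\widetilde\lambda\widetilde z}\ge0$. Expanding this and applying the Cauchy--Schwarz inequality, we obtain
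\[
\big(\norm{z_\lambda}-\norm{\widetilde z}\big)\big(\lambda\norm{z_\lambda}-\widetilde\lambda\norm{\widetilde z}\big)\le0\,.
\]
For $\lambda=\lambda_-$, the first factor is positive by~\eqref{eq:bracket}. Thus, $\widetilde\lambda c\ge\widetilde\lambda\norm{\widetilde z}\ge\lambda_-\norm{z_{\lambda_-}}>\lambda_-c$, so that $\widetilde\lambda>\lambda_-$ and $\norm{\widetilde z}=c$. For $\lambda=\lambda_+$, the first factor is then negative. Thus, $\widetilde\lambda c\le\lambda_+\norm{z_{\lambda_+}}<\lambda_+c$, so that $\widetilde\lambda<\lambda_+$.

By Lemma~\ref{lem:convexity}, we have $\widetilde\mu=X\est^{\widetilde\lambda}$. Since $F(f)$ is convex, it holds that $aF(f)+bF(f)=(a+b)F(f)$ for $a,b\ge0$. Consequently, $\lambda\mapsto\dist(\varepsilon,\lambda F(f))$ is convex, and its maximum over $[\lambda_-,\lambda_+]$ is attained at an endpoint. Displays~\eqref{eq:pathwise} and~\eqref{eq:event} now yield
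\[
\norm{\widetilde\mu-f}\le\dist\big(\varepsilon,\widetilde\lambda F(f)\big)\le\lambda_+r\,,
\]
which is the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cs}]
We follow the argument of~\cite{CRPW12}. Let
\[
T:=\Big\{\frac{\mu-\theta}{\norm{\mu-\theta}}:\ \mu\in W\setminus\{\theta\},\ h(\mu)\le h(\theta)\Big\}\,.
\]
If $T$ is empty, there is nothing to prove. Otherwise, note that $\ip z{\mu-\theta}\le h(\mu)-h(\theta)$ for all $z\in F(\theta)$ and $\mu\in W$. Hence, for all $z\in F(\theta)$ and $v\in T$,
\[
\ip Zv\le\ip{Z-z}v\le\norm{Z-z}\,.
\]
Lemma~\ref{lem:faces} then gives $\E\sup_{v\in T}\ip Zv\le\E\dist(Z,F(\theta))\le r_m$. By~(F4) and the assumption on~$N$, it holds with probability at least $1-e^{-x}$ that $Av\neq0$ for all $v\in T$. On this event, every $\mu\in W\setminus\{\theta\}$ with $A\mu=A\theta$ satisfies $h(\mu)>h(\theta)$.
\end{proof}

\end{document}
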